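\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}

\title{Finite time singularities and surgeries of the modified Laplacian co-flow of G$_2$ structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We show that every surgery along a framed link of 3-spheres in a closed spin 7-manifold is performed by some solution of the modified Laplacian co-flow. The solution forms conical singularities in finite time with bounded torsion and scalar curvature, and then continues through a G$_2$ flop. In particular, bounded torsion does not imply that this flow extends smoothly, and the flow can turn the standard 7-sphere into any exotic 7-sphere.
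\end{abstract}

\section{Introduction}

A G$_2$ structure on a 7-manifold is a 3-form $\phi$ which can be written pointwise, in a suitable coframe, as
\[e^{123}+e^{145}+e^{167}+e^{246}-e^{257}-e^{347}-e^{356}.\]
It determines an orientation, a metric $g$, a 4-form $\psi=*\phi$, and a torsion tensor $\bT$ equivalent to $\nabla\phi$. The 4-forms arising in this way are called positive. Once the orientation is fixed, $\psi$ determines $\phi$. The structure is co-closed if $\dd\psi=0$. By Crowley-Nordstr\"om \cite{CN}, every closed spin 7-manifold has co-closed G$_2$ structures.

Grigorian \cite{Grigorian}, modifying a flow of Karigiannis-McKay-Tsui \cite{KMT}, introduced the modified Laplacian co-flow
\begin{equation}\frac{\partial}{\partial t}\psi=\Delta_\psi\psi+2\dd((A-\mathrm{Tr}\bT)\phi),\qquad \dd\psi=0.\label{flow}\end{equation}
Here $A$ is a constant and $4\mathrm{Tr}\bT=*(\dd\phi\wedge\phi)$. He proved short time existence and uniqueness.

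Chen \cite{Chen} studied the singularities of a class of flows containing (\ref{flow}). He proved that if the torsion and the scalar curvature $R$ grow slowly enough at a finite time singularity, then some blow-up limit is torsion-free and has maximal volume growth. This leaves open whether such singularities occur, and what happens after them. For the Laplacian flow, Lotay-Wei \cite{LW} asked whether bounded torsion already prevents singularities. Fine-Yao \cite{FY} proved that it does in the hypersymplectic case; see also \cite{LiLi}. To our knowledge, the known compact singular solutions of (\ref{flow}) and of related flows, such as those in \cite{DS}, come from reductions to ordinary differential equations, and no continuation past a singularity was known.

We answer both questions for (\ref{flow}). The singular time is normalized to be $0$.

\begin{theorem}\label{main}
Let $M$ be a closed spin 7-manifold. Fix a homotopy class of G$_2$ structures, a class in $H^4(M,\mathbb R)$, a constant $A$ and an odd integer $\ell\ge3$. Let $S\subset M$ be a non-empty finite disjoint union of framed embedded 3-spheres, and let $M'$ be obtained by surgery along $S$. Then there exist $T>0$ and smooth solutions $\psi(t)$ of (\ref{flow}), on $M$ for $t\in[-T,0)$ and on $M'$ for $t\in(0,T]$, with the following properties.
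\begin{enumerate}
\item For $t<0$, $\psi(t)$ lies in the given homotopy class and cohomology class, and
\[\sup_{M\times[-T,0)}(|\bT|+|R|)<\infty.\]
\item $C^{-1}|t|^{-2\ell}\le\sup|\mathrm{Rm}|\le C|t|^{-2\ell}$ for small $t\ne0$. On both sides of $t=0$, each component of $S$ gives a blow-up limit equal to the Bryant-Salamon manifold $S^3\times\mathbb R^4$, whose holonomy is G$_2$.
\item There are open embeddings of $M\setminus S$ into $M$ and into $M'$ under which the two solutions pull back to a single solution on $(M\setminus S)\times[-T,T]$, smooth across $t=0$.
\item The completion of $(M\setminus S,g(0))$ has one conical point with link $S^3\times S^3$ for each component of $S$. It is the Gromov-Hausdorff limit of the solution from both sides.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{exotic}
Let $M'$ be any closed 2-connected 7-manifold, for example any exotic 7-sphere. Then there is a solution of (\ref{flow}) which starts on the standard $S^7$, has one singular time as in Theorem \ref{main}, and continues on $M'$.
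\end{corollary}

The transition in Theorem \ref{main} is the G$_2$ flop found in M-theory by Acharya \cite{Acharya} and Atiyah-Maldacena-Vafa \cite{AMV}. No global symmetry is assumed. The initial data are specially chosen and we do not claim stability. The torsion bound is asserted only for $t<0$. We prove nothing here about the Laplacian flow of closed structures.

The idea of matching a stationary core to a caloric polynomial on a cone comes from Vel\'azquez \cite{Velazquez}. Stolarski showed that some of these mean curvature flows have bounded mean curvature \cite{St1}, and used the idea for Ricci flow \cite{St2}. Angenent-Daskalopoulos-Sesum \cite{ADS} continued Vel\'azquez's solution past the singular time. For Ricci flow, Angenent-Knopf \cite{AK} found non-compact self-similar changes of topology, and a singularity with bounded scalar curvature in high dimensions was recently announced in \cite{OpenAI}.

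We work with a 3-form potential for $\psi$. The volume of the collapsing sphere then becomes the boundary derivative of a solution of the heat equation on a half line. The main difficulty is that the Laplacian on the core has a resonance, as in the three dimensional critical heat equation \cite{DMWZZ}. Here the resonant 3-form is closed, so it does not enter the non-linear terms.

Section 2 concerns the Bryant-Salamon manifold, and Section 3 glues it into $M$. Sections 4 and 5 contain the linear and the non-linear theory. We construct the singularity in Section 6 and continue the flow in Section 7.

\section{Bryant-Salamon manifold}

Throughout, $\Delta=\dd\dd^*+\dd^*\dd$. The notation $O(r^a)$ refers to the pointwise norm and includes the corresponding bounds for derivatives.

View $S^3$ as the unit quaternions, and set
\[\Sigma=\{(x_1,x_2,x_3)\in(S^3)^3:x_1x_2x_3=1\},\quad C=(0,\infty)\times\Sigma,\quad Y=S^3\times\mathbb H.\]
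Identify $C$ with $\{y\neq0\}\subset Y$ by $(x,y)=(x_1,rx_2)$. The group $SU(2)^3$ acts by $(x,y)\mapsto(g_2xg_3^{-1},g_3yg_1^{-1})$. We use the following facts from \cite{BS,AW}. There are invariant torsion-free structures $\phi_C$ on $C$ and $\phi_Y$ on $Y$ with holonomy G$_2$. The first is conical, with $\phi_C=\dd(r^3\omega/3)$ for a 2-form $\omega$ on $\Sigma$. The second is complete and asymptotic to the first. Cyclic permutations of the $x_i$ preserve $\phi_C$. The involution $\iota(x,y)=(x^{-1},xy)$ is an isometry of both metrics, with $\iota^*\phi=-\phi$ and $\iota^*\psi=\psi$.

Let $\cH\cong\mathbb R^2$ be the space of harmonic 3-forms on $\Sigma$. Its elements have norm $O(r^{-3})$ on $C$. The formula $*_C(\dd r\wedge h)=jh$ defines a rotation $j$ of $\cH$ through a right angle. The isotropy representation of $\Sigma$ is $\mathbb R^3\oplus\mathbb R^3$. So the invariant vector fields on $C$ are radial, and the invariant 2-forms are the forms $a(r)\omega$. By averaging, every closed invariant 3-form on the end is $h+\dd(a(r)\omega)$ with $h\in\cH$. After a radial change of coordinates and a scaling, we therefore have
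\[\phi_Y=\phi_C+e\quad\text{on }\{r\ge1\},\qquad e\in\cH.\]
Here $e\ne0$ because $S^3\times\{0\}$ is calibrated. Put $b=je$.

On $\Sigma$, the form $\phi_C$ is exact and $\partial_r\lrcorner\psi_C$ is co-exact. By invariance, the elements of $\cH$ are pointwise orthogonal to both, so they lie in $\Lambda^3_{27}$. The derivative of $\phi\mapsto\psi$ is $*(\frac43\pi_1+\pi_7-\pi_{27})$. Hence
\begin{equation}\psi_Y=\psi_C+\dd r\wedge b+O(r^{-6}),\qquad \mathrm{Vol}_Y=(1+O(r^{-6}))\mathrm{Vol}_C.\label{expansion}\end{equation}
Let $B_C=\frac14r\partial_r\lrcorner\psi_C$, so that $\dd B_C=\psi_C$.

\begin{lemma}\label{forms}
There are smooth 3-forms $B_Y,\theta,Z$ on $Y$ and $h_0\in\cH$ such that
\begin{align*}
\dd B_Y&=\psi_Y,&B_Y&=B_C+rb+h_0+O(r^{-5}),\\
\dd\theta=\dd^*\theta&=0,&\theta&=e+O(r^{-6}),\\
\Delta Z&=0,&Z&=rb+O(r^{-3}).
\end{align*}
\end{lemma}
\begin{proof}
A closed $O(r^{-6})$ 4-form on the end has an $O(r^{-5})$ primitive, obtained by radial integration from infinity. Since $H^4(Y)=0$, $\psi_Y$ has an invariant primitive. By (\ref{expansion}), it has the required expansion up to a term $\dd(a\omega)$. We remove this term after cutting off $a$ near the zero section.

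Let $X=\nabla u$ be the smooth radial vector field with $\mathrm{div}X=7$. By (\ref{expansion}), $X=(r+O(r^{-5}))\partial_r$. So $\theta=\phi_Y-\frac13\mathcal L_X\phi_Y$ is closed and equals $e+O(r^{-6})$. Up to a constant, it is the section of $\Lambda^3_{27}$ given by the trace-free Hessian of $u$. This tensor is divergence-free because $\mathrm{Ric}=0$. Therefore $\theta$ is $L^2$-orthogonal to $\dd(V\lrcorner\phi_Y)$ for every compactly supported $V$, that is, $\pi_7\dd^*\theta=0$. Invariant 2-forms are multiples of $\partial_r\lrcorner\phi_Y$, so $\dd^*\theta=0$.

Finally, $-*\theta=\dd r\wedge b+O(r^{-6})$ is closed and $\iota$-invariant. Let $Z$ be a primitive invariant under $SU(2)^3$ and $\iota$. Since $\iota^*\omega=-\omega$, we have $\dd^*Z=0$, and no term $\dd(a\omega)$ occurs in the expansion of $Z$.
\end{proof}

Using radial parallel transport, the Laplacian on 3-forms on $C$ is
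\[\Delta_C=-\partial_r^2-\frac6r\partial_r+\frac{\mathcal S}{r^2},\]
where $\mathcal S$ is a self-adjoint elliptic operator on $\Sigma$.

\begin{lemma}\label{gap}
The eigenvalues of $\mathcal S$ have the form $\mu(\mu+5)$ with $\mu\ge-2$. The eigenspace for $\mu=-2$ is $\cH$. For an $\cH$-valued function $f(r)$, we have $\Delta_Cf=-f''$.
\end{lemma}
\begin{proof}
By separation of variables \cite{Cheeger}, the eigenvalues of $\mathcal S$ are $\nu^2-\frac{25}4$, where $\nu$ is one of the following:
\begin{itemize}
\item $\sqrt{\sigma+1/4}$, for an eigenvalue $\sigma\ge0$ of $\Delta_\Sigma$ on co-closed 3-forms;
\item $\sqrt{\sigma+1/4}\pm1$, for an eigenvalue $\sigma>0$ on co-exact 2-forms;
\item $\sqrt{\sigma+9/4}$, for an eigenvalue $\sigma\ge0$ on closed 2-forms.
\end{itemize}
So it is enough to exclude a co-exact 2-form $\gamma$ with eigenvalue $\sigma\le2$. A power of $r$ times $\gamma$ would be harmonic on $C$, with norm homogeneous of degree $\kappa=\sqrt{\sigma+1/4}-5/2\in(-2,-1]$. Its $\Lambda^2_7$ part corresponds to a harmonic 1-form of the same degree. This 1-form vanishes, since $\Delta_C=\nabla^*\nabla$ on 1-forms and $\kappa(\kappa+5)<0$. Thus $\gamma$ is primitive of type $(1,1)$. But $\Sigma$ has no co-closed primitive $(1,1)$ eigenforms with eigenvalue in $(0,12)$ \cite{MS,KL}. The last statement is a direct calculation.
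\end{proof}

\begin{lemma}\label{hardy}
Let $D=\dd+\dd^*$ and $s=(1+r^2)^{1/2}$. There are arbitrarily small $\delta'>0$ such that all compactly supported 3-forms $v$ on $Y$ satisfy
\[\int_Y|v|^2s^{2\delta'-1}\le C\int_Y|Dv|^2s^{2\delta'+1}.\]
\end{lemma}
\begin{proof}
By Lockhart-McOwen \cite{LM}, $D$ is Fredholm at rate $-3-\delta'$ for $\delta'$ outside a discrete set. So we only need to show that a closed and co-closed 3-form $v=O(r^{-3-\delta'})$ vanishes. Radial integration and $H^3_c(Y)=0$ give $v=\dd\gamma$ with $\gamma=O(r^{-2-\delta'})$. The boundary term in $\int\langle v,\dd\gamma\rangle$ is $O(r^{1-2\delta'})$, so we first improve the decay.

By the list in the proof of Lemma \ref{gap}, the leading term of $v$ has rate $-\frac52-\nu$, and it is closed and co-closed on $C$. Its $\Lambda^3_1$ and $\Lambda^3_7$ parts vanish, since those of $v$ vanish by the maximum principle. A homogeneous closed and co-closed 3-form of rate $\kappa\in(-4,-3)$ is $\dd(r^{\kappa+3}\xi)$, where $\xi$ is a co-closed 2-form on $\Sigma$ with $\Delta_\Sigma\xi=(\kappa+3)(\kappa+4)\xi$. This eigenvalue is negative, so no such rate occurs. Hence $v=O(r^{-4+\epsilon})$ and $\gamma=O(r^{-3+\epsilon})$ for every $\epsilon>0$. The boundary term is now $O(r^{-1+2\epsilon})$, and integration by parts gives $v=0$.
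\end{proof}

\section{Background G$_2$ structures}

Let $m_\lambda(x,y)=(x,y/\lambda)$ and define
\[\phi_\lambda=\lambda^3m_\lambda^*\phi_Y,\quad B_\lambda=\lambda^4m_\lambda^*B_Y,\quad\psi_\lambda=\dd B_\lambda,\quad\theta_\lambda=m_\lambda^*\theta,\quad Z_\lambda=\lambda m_\lambda^*Z.\]
By Lemma \ref{forms}, for $r\ge\lambda$,
\begin{equation}\begin{gathered}
B_\lambda=B_C+\lambda^3rb+\lambda^4h_0+O(\lambda^6r^{-5}),\\
\theta_\lambda=e+O(\lambda^3r^{-6}),\qquad Z_\lambda=rb+O(\lambda r^{-3}).
\end{gathered}\label{scaled}\end{equation}
The remainders obey the same bounds after applying $\lambda\partial_\lambda$. Fix a cut-off function $\chi$ equal to 1 on $(-\infty,1]$ and to 0 on $[2,\infty)$. We write $\chi=\chi(r)$ and $\zeta=1-\chi(r/\lambda)$. For small $\lambda$, the closed form
\begin{equation}\hat\psi=\dd(\chi B_\lambda+(1-\chi)B_C)\label{background}\end{equation}
is positive. It equals $\psi_\lambda$ for $r\le1$ and $\psi_C$ for $r\ge2$.

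The framing identifies a neighborhood of each component of $S$ with $Y$. A reflection of $\mathbb H$ does not change the surgery, so we may assume that the orientations agree. Whatever we do near one component is done near all of them. Points outside these neighborhoods are regarded as having large $r$.

We use the relative h-principle \cite{CN,Mayther}. It says that a positive 4-form which is closed near a compact submanifold $U$, and represents there the restriction of a given class, is homotopic relative to $U$ to a closed positive form in that class. Take $U=\{r\le3\}\simeq S^3$. The space of positive forms at a point is homotopy equivalent to $\mathbb{RP}^7$, and $\pi_3(\mathbb{RP}^7)=0=H^4(U)$. So the prescribed classes contain a co-closed structure equal on $U$ to (\ref{background}), for one small $\lambda$. Replacing it by $\psi_C$ on $\{0<r\le3\}$ gives a co-closed structure $\psi_0$ on $M_0=M\setminus S$.

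Multiplying lengths by $\Lambda$ and time by $\Lambda^2$ changes $A$ to $A/\Lambda$. Given $\eps>0$, we may therefore assume the following. We have $\psi_0=\psi_C$ on $\{r\le10\}$, the geometry of $\{r\ge\frac1{10}\}$ is bounded independently of $\eps$, and
\begin{equation}|A|+\|\bT(\psi_0)\|_{C^2}\le\eps^3.\label{small}\end{equation}
From now on, $\hat\psi$ is (\ref{background}) in the rescaled coordinates, extended by $\psi_0$. It is in the prescribed classes, up to the scaling. Indeed, varying $\lambda$ and the cut-off radius gives a homotopy through positive forms, and changes the primitive only inside the tubular neighborhood.

We may also fill $M_0$ with $Y$ after a cyclic permutation, that is, by $(x,y)=(x_2,rx_3)$. The diffeomorphism $(x,y)\mapsto(\overline{xy},x)=(rx_1,x_2)$ shows that this replaces $S^3\times\mathbb H$ by $\mathbb H\times S^3$. So the result is $M'$.

In Sections 4 and 5 we work either on $M$ with $I=(-T,0)$, or on $M'$ with $I=(0,T)$. We set
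\begin{equation}k=3\ell,\qquad\lambda(t)=\eps|t|^\ell\ \text{ for }t<0,\qquad\lambda(t)=2^{-1/3}\eps t^\ell\ \text{ for }t>0.\label{lambda}\end{equation}
Norms and operators refer to $\hat\psi(t)$. Its torsion vanishes on $\{r\le1\}$ and is $O(\eps^3)$ elsewhere. Its metric satisfies $|\partial_t\hat g|\lesssim|t|^{-1}$. Constants in $\lesssim$ are independent of $\eps$ and $T$ unless we say otherwise. Put
\[s=\chi\,(r^2+\lambda^2)^{1/2}+1-\chi,\qquad\rho=(s^2+|t|)^{1/2}.\]
Let
\[|u|_m=\sum_{i\le m}s^i\sup|\nabla^iu|+s^{m+1/2}[\nabla^mu]_{1/2}\]
be the spatial H\"older norm on a ball around the given point, whose radius is a small fixed multiple of $s$. We use the interior parabolic Schauder estimates which require H\"older continuity only in space \cite{Brandt,Lieberman}.

Fix $0<\delta<1/(100\ell)$ such that every $\mu\neq-2$ in Lemma \ref{gap} satisfies $\mu\ge-2+2\delta$. Call $n>4$ generic if $n-\mu\notin\mathbb Z$ for all $\mu$. For generic $n$, define norms on continuous time-dependent 3-forms by
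\begin{gather*}
\|F\|_{\mathcal F}=\sup\frac{|F|_0}{W},\qquad W=s^{\delta-4}\rho^{n-\delta},\\
\|\beta\|_{\mathcal X}=\sup\left(\frac{|\beta|_2}{s^{-3}\rho^{n+1}}+\frac{|\dd\beta|_1}{s^{-3}\rho^n(\rho/s)^{7\delta}}\right).
\end{gather*}
We also need two intermediate radii:
\[K=(\sqrt{|t|}/\lambda)^{2\delta},\qquad r_*=K\lambda,\qquad h=K^2\lambda.\]
As $T\to0$, we have $K\to\infty$ uniformly in $\eps\le1$, and $\lambda\ll r_*\ll h\ll|t|$.

\section{Linear estimate}

We begin on the cone, where we take $s=r$.

\begin{lemma}\label{cone}
Let $F$ be a 3-form on $C\times I$, supported in $\{r_*\le r\le2\}$, with $|F|_0\le W$. Then $(\partial_t+\Delta_C)u=F$ has a solution
\[u=c(t)e+a(t)rb+u',\]
depending linearly on $F$, such that for $r\le4$,
\begin{gather}|u'|_2\lesssim r^2W,\qquad|c|\lesssim|t|^{\frac{n+1}2},\qquad|a|\lesssim|t|^{\frac n2},\label{cone1}\\
|\dot c|+r_*|\dot a|\lesssim r_*^{\delta-1}|t|^{\frac{n-\delta}2}.\label{cone2}\end{gather}
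If $I=(0,T)$, then $u$ vanishes at $t=0$.
\end{lemma}
\begin{proof}
Extend $F$ by zero to all times and decompose it by the eigenspaces of $\mathcal S$.

\emph{High modes.} For a large constant $\Lambda=\Lambda(n)$,
\[\Big(\partial_t-\partial_r^2-\frac6r\partial_r+\frac\Lambda{r^2}\Big)(r^2W)\ge W.\]
On the sum of the eigenspaces above $\Lambda$, solve with zero initial and boundary data on annuli exhausting $C$. By Kato's inequality, the $L^2(\Sigma)$ norm of the solution is a subsolution of the displayed operator, with right hand side $\lesssim W$. So this norm is $\lesssim r^2W$. The Schauder estimate gives the bound in (\ref{cone1}). Finitely many modes remain.

\emph{Modes with $\mu>-2$.} Write the coefficient of a unit eigensection as $r^\mu f$. Then
\[f_t-f_{rr}-\frac{d-1}rf_r=G,\qquad|G|\lesssim r^q\rho^{n-\delta},\]
where $d=7+2\mu$ and $q=\delta-4-\mu\in(-d,-2)$. Let $p=n-2-\mu$, so that $p>-d$. Let $f_i$ be the potential of $G\,1_{\{2^i\le\rho<2^{i+1}\}}$ for the radial heat kernel
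\[\frac{(rr')^{1-d/2}}{2t}I_{d/2-1}\Big(\frac{rr'}{2t}\Big)\exp\Big(-\frac{r^2+r'^2}{4t}\Big).\]
Consider the rescaled function $2^{-ip}f_i(2^ir,4^it)$. It is $\lesssim r^{q+2}$, because $r^{q+2}$ is a supersolution. By the kernel formula, it is $\lesssim\rho^{-d}$ for $\rho\ge4$. For $\rho\le\frac12$ it is a smooth function of $(r^2,t)$, with uniform bounds.

Let $P_i$ be the part of the Taylor series of $f_i$ at $(0,0)$ of parabolic degree less than $p$. It solves the homogeneous equation. Since $p\notin\mathbb Z$ and $p>-d$, there is $\kappa>0$ such that
\[|f_i-P_i|\lesssim\rho^p\min(\rho/2^i,2^i/\rho)^\kappa\]
unless $\frac12\le\rho/2^i\le4$. Hence $f=\sum_i(f_i-P_i)$ converges, and $|f|\lesssim r^{q+2}\rho^{n-\delta}$. That is, $|r^\mu f|\lesssim r^2W$. We again apply the Schauder estimate.

\emph{The space $\cH$.} Here the equation is $f_t-f_{rr}=G$ for $\cH$-valued functions, with $|G|_{\cH}\lesssim r^{\delta-1}\rho^{n-\delta}$. Extend the $e$-component evenly and the $b$-component oddly to $r\in\mathbb R$. Repeat the previous construction with the heat kernel of $\mathbb R$ and $p=n+1$.

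The mean of $|r|^{\delta-1}$ on any parabolic cylinder of radius $\varrho$ is $\lesssim\varrho^{\delta-1}$. So the rescaled potentials are bounded in the parabolic space $C^{1+\delta}$. Summing, we get $|f|_{\cH}+\rho|f_r|_{\cH}\lesssim\rho^{n+1}$, and the $C^{1+\delta}$ seminorm of $f$ on each dyadic shell is $\lesssim\rho^{n-\delta}$.

Define $ce=f(0,t)$ and $ab=f_r(0,t)$. On a cylinder of radius $\varrho\ll\rho$, the function $f$ differs from an affine function of $r$ by $O(\varrho^{1+\delta}\rho^{n-\delta})$. The interior estimate with $\varrho$ comparable to $r$ gives (\ref{cone1}). Now take a cylinder centered at $r=0$ whose radius is a small multiple of $r_*$. There $G=0$, and the interior estimate gives (\ref{cone2}).

If $I=(0,T)$, every $f_i$ vanishes for $t\le0$, so every $P_i$ is zero.
\end{proof}

\begin{theorem}\label{linear}
For small $T$, the operator $L=\partial_t+\Delta$ has a linear right inverse $\mathcal G$ with $\|\mathcal GF\|_{\mathcal X}\lesssim\|F\|_{\mathcal F}$. If $I=(0,T)$, then $\mathcal GF\to0$ locally uniformly on $M_0$ as $t\to0$.
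\end{theorem}
\begin{proof}
Let $\|F\|_{\mathcal F}\le1$. We construct $\beta$, linear in $F$, with $\|\beta\|_{\mathcal X}\lesssim1$ and $\|L\beta-F\|_{\mathcal F}\le\frac12$. A Neumann series then gives $\mathcal G$. When $I=(0,T)$, each piece of $\beta$ will vanish at $t=0$.

\emph{Step 1: the conical region.} Apply Lemma \ref{cone} to $F_1=\chi\,(1-\chi(r/r_*))F$. Set
\[\beta_1=\chi(r/2)\big(\zeta u'+c\theta_\lambda+a\tilde Z\big),\qquad\tilde Z=\chi(r/r_*)Z_\lambda+(1-\chi(r/r_*))rb.\]
Since $\dd\theta_\lambda=0$, (\ref{cone1}) gives $\|\beta_1\|_{\mathcal X}\lesssim1$.

On $\{r\le2r_*\}$, we have
\[L\beta_1=L(\zeta u')+\partial_t(c\theta_\lambda)+\partial_t(a\tilde Z)+a\Delta\tilde Z.\]
The first three terms are $\lesssim W$. This follows from (\ref{cone1}), (\ref{cone2}) and the equation $\partial_tu'=F_1-\Delta_Cu'-\dot ce-\dot arb$. The last term vanishes for $r\le r_*$. By (\ref{scaled}), elsewhere it is
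\[\lesssim|t|^{n/2}\lambda r_*^{-5}\lesssim K^{-1}(\sqrt{|t|}/\lambda)^\delta W\le W.\]

On $\{2r_*\le r\le1\}$, we have $\beta_1=u+c(\theta_\lambda-e)$, so
\[L\beta_1-F_1=(\Delta-\Delta_C)(u'+arb)+\partial_t(c(\theta_\lambda-e)).\]
The first term is $\lesssim(\lambda/r)^3r^{-4}\rho^n\lesssim K^{-5/2}W$. The second is $\lesssim r_*^{\delta-1}|t|^{\frac{n-\delta}2}\lambda^3r^{-6}\lesssim K^{-3}W$.

On $\{r\ge1\}$ the error is bounded. Using cut-off functions, we conclude that
\[F-L\beta_1=F_2+F_3+O(K^{-5/2}W).\]
Here $F_2$ and $F_3$ are bounded in $\mathcal F$, and are supported in $\{r\ge\frac12\}$ and $\{r\le4r_*\}$ respectively.

\emph{Step 2: the outer region.} Solve $L\beta=F_2$ on $\{r\ge\frac18\}$ with zero initial and boundary data. The maximum principle gives $|\beta|\lesssim T$. Hence $|\beta|_2\lesssim1$ on $\{r\ge\frac14\}$, and $|\beta|_2\lesssim T$ on $\{\frac14\le r\le\frac13\}$. Cutting off in the latter region gives $\beta_2$, bounded in $\mathcal X$, with $\|L\beta_2-F_2\|_{\mathcal F}\lesssim T$.

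\emph{Step 3: the core.} On the closed manifold, solve the damped equation
\[L\beta_3+h^{-2}\beta_3=F_3\]
with zero initial data. If $I=(0,T)$, start at $t_0>0$ and let $t_0\to0$; the energy estimate below gives convergence.

Let $v=\exp(\kappa s/h)\beta_3$ for a small fixed $\kappa>0$, and let $\mathcal E=\int|v|^2$. The logarithmic time derivatives of the weight and of the metric are $\lesssim(h|t|)^{-1}\ll h^{-2}$. The weight is bounded on the support of $F_3$. So
\[\dot{\mathcal E}+2\int|Dv|^2+\frac3{2h^2}\mathcal E\le C\int|F_3||v|.\]
Lemma \ref{hardy} is scale invariant. We apply it to $\chi(r/h)v$, with $\delta'\le\delta/2$, and obtain
\[\int_{r\le h}|v|^2s^{2\delta'-1}\lesssim h^{1+2\delta'}\Big(\int|Dv|^2+h^{-2}\mathcal E\Big).\]
Also $\int|F_3|^2s^{1-2\delta'}\lesssim|t|^{n-\delta}r_*^{2\delta-2\delta'}$. By the Cauchy-Schwarz inequality and $r_*=h/K$,
\[\dot{\mathcal E}+h^{-2}\mathcal E\le CK^{-\delta}|t|^{n-\delta}h^{1+2\delta}.\]
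Both $K$ and $h$ are multiples of powers of $|t|$, and $h^2\ll|t|$. It follows that
\[\mathcal E\lesssim K^{-\delta}|t|^{n-\delta}h^{3+2\delta}.\]

Now use the interior estimate on cylinders of radius comparable to $\min(s,h)$. Where $s\ge h$, the exponential weight absorbs all powers of $s/h$. We get
\[|\beta_3|_2\lesssim K^{-\delta/2}(h/s)^{3/2+\delta}\min(1,h/s)\,s^2W.\]
So the error $h^{-2}\beta_3$ is $\lesssim K^{-\delta/2}W$. Moreover, $s\ge\lambda$ implies $h/s\le(\rho/s)^{4\delta}$. Thus $|\beta_3|_2\lesssim s^{-2}\rho^n(\rho/s)^{7\delta}$, and $\|\beta_3\|_{\mathcal X}\lesssim1$.

For small $T$, the form $\beta=\beta_1+\beta_2+\beta_3$ has the required properties.
\end{proof}

\section{Perturbation theorem}

Equation (\ref{flow}) can be written as $\partial_t\psi=\dd P(\psi)$, where
\[P(\psi)=*\dd\phi+2(A-\mathrm{Tr}\bT)\phi.\]
We recall the calculation behind Grigorian's choice of gauge \cite{Grigorian}. At a torsion-free structure, consider a variation $w=4f\psi+\alpha\wedge\phi+w_{27}$ of $\psi$. The variation of $\phi$ is $-*w+7f\phi+2*(\alpha\wedge\phi)$. So the variation of $*\dd\phi$ is
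\[-\dd^*w+7*(\dd f\wedge\phi)+2\dd^*(\alpha\wedge\phi).\]
The middle term lies in $\Lambda^3_7=\{V\lrcorner\psi\}$. Next,
\[\dd^*(\alpha\wedge\phi)=(\dd^*\alpha)\phi+\sum_i\nabla_i\alpha\wedge(e_i\lrcorner\phi)\equiv(\dd^*\alpha)\phi+\dd(\alpha\lrcorner\phi)\mod\Lambda^3_7,\]
because skew endomorphisms map $\phi$ into $\Lambda^3_7$. Finally, the variation of $\mathrm{Tr}\bT$ is $\frac14\langle\dd^*(\alpha\wedge\phi),\phi\rangle=\dd^*\alpha$. It follows that there is a linear first order operator $V$ such that, at the background $\hat\psi$,
\begin{equation}P(\hat\psi+w)-P(\hat\psi)=-\dd^*w+2\dd(\alpha(w)\lrcorner\hat\phi)-V(w)\lrcorner\hat\psi+Q(w).\label{linearization}\end{equation}
Here $Q(w)$ is a sum of terms $w*\nabla w$, $\hat\bT*w$ and $Aw$, with coefficients depending smoothly on $w$.

On the cone, let $f$ be $\cH$-valued. Then $\dd f=\dd r\wedge f_r$ has type 27, and the corresponding variation of $\phi$ is $-jf_r$. Therefore
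\begin{equation}DP_{\psi_C}(\dd f)=f_{rr}-2Ajf_r.\label{radial}\end{equation}

\begin{theorem}\label{perturb}
Let $n>2k+\frac12$ be generic. Let $\psi_a=\hat\psi+\eta$ be smooth and closed, with $\partial_t\psi_a=\dd P(\psi_a)-\dd E$. Assume that
\begin{equation}|\eta|_1\lesssim\eps^3s^{-2}\rho^{2k-1},\qquad|E|_0\lesssim\eps^3W,\label{hypothesis}\end{equation}
and that the higher norms obey these bounds with some finite constants. If $\eps$ is small, and $T$ is small depending on $\eps$, then there is $\beta$ with $\|\beta\|_{\mathcal X}\lesssim\eps^3$ such that $\psi=\psi_a+\dd\beta$ is a smooth solution of
\begin{equation}\partial_t\psi=\dd P(\psi)+\mathcal L_{V(\dd\beta)}\psi.\label{gauged}\end{equation}
For $|t|\le T/2$, the higher norms of $\beta$ and $\dd\beta$ obey the bounds defining $\mathcal X$, with some finite constants. If $I=(0,T)$, then $\beta\to0$ in $C^\infty_{loc}(M_0)$ as $t\to0$.
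\end{theorem}
\begin{proof}
Define
\[N(w)=P(\psi_a+w)-P(\psi_a)+\dd^*w-2\dd(\alpha(w)\lrcorner\hat\phi)+V(w)\lrcorner(\psi_a+w).\]
If $L\beta=E+N(\dd\beta)$, then applying $\dd$ gives (\ref{gauged}). So we look for a fixed point of $\beta\mapsto\mathcal G(E+N(\dd\beta))$ in a ball of radius $C\eps^3$ in $\mathcal X$.

Let $w_i=\dd\beta_i$, with $\beta_1,\beta_2$ in this ball. By (\ref{linearization}) and (\ref{small}),
\[|N(w_1)-N(w_2)|_0\lesssim s^{-1}\big(|\eta|_1+|w_1|_1+|w_2|_1+\eps^3s\big)|w_1-w_2|_1.\]
By Theorem \ref{linear}, the Lipschitz constant of our map is therefore
\[\lesssim\sup\ \eps^3\Big(s^{-2}\rho^{2k-1}+s^{-3}\rho^n(\rho/s)^{7\delta}+s\Big)(\rho/s)^{8\delta}.\]
Where $s\ge\sqrt{|t|}$, this is $\lesssim\eps^3$. Where $s\le\sqrt{|t|}$, we use $s\ge\lambda$ and $\eps^3|t|^k\le2\lambda^3$. This bounds it by a multiple of
\[(\lambda/\sqrt{|t|})^{1-8\delta}+\eps^{-15\delta}|t|^{1/4-15\delta\ell}+\eps^3.\]
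So $\psi_a+w_i$ is positive, and the map is a contraction of the ball.

The form $w=\dd\beta$ satisfies $Lw=\dd E+\dd N(w)$. The principal part of this system is a small perturbation of $L$. The interior estimates at scale $s$ give the higher bounds for $w$, and then those for $\beta$. If $I=(0,T)$, they hold up to $t=0$ on $M_0$, since the initial data vanish.
\end{proof}

Pulling back a solution of (\ref{gauged}) by the flow of $-V(\dd\beta)$ gives a solution of (\ref{flow}).

Both approximate solutions below are built from a 3-form $\Gamma$ by the formulas
\begin{equation}\begin{split}
\psi_a&=\hat\psi+\dd\Gamma+2A\,\dd\chi\wedge\int_0^t\phi_{\lambda(t')}\dd t',\\
E&=P(\psi_a)-2A\chi\phi_\lambda-\partial_t(\chi B_\lambda+\Gamma).
\end{split}\label{ansatz}\end{equation}
Since $\dd\phi_\lambda=0$, we have $\partial_t\psi_a=\dd P(\psi_a)-\dd E$. The last term of $\psi_a$ is supported in $\{1\le r\le2\}$, where $\phi_\lambda=\phi_C+\lambda^3e$. It is exact, because $\phi_C$ and $e$ extend from this region to closed forms on $Y$. Note also that $2A\phi_\lambda=P(\psi_\lambda)$.

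\section{Finite time singularity}

\begin{theorem}\label{before}
For small $\eps$ and $T$, there is a solution of (\ref{gauged}) on $M\times(-T,0)$, in the prescribed classes, with bounded torsion. As $t\to0$, it converges in $C^\infty_{loc}(M_0)$ to
\begin{equation}\psi(0)=\psi_0+\dd\Big(-\frac{\eps^3k!}{(2k+1)!}\chi\,r^{2k+1}b+\gamma\Big),\qquad|\gamma|_2\lesssim\eps^3s^{2k-1}.\label{limit}\end{equation}
The higher norms of $\gamma$ obey the same bound with some finite constants.
\end{theorem}
\begin{proof}
Since $k$ is odd, the second and third terms of $B_\lambda$ in (\ref{scaled}) add up to
\[p=-\eps^3t^krb+\eps^4t^{4\ell}h_0=:\sum_it^ip_i(r).\]
Let $f=\sum_{i<4\ell}t^if_i(r)$ be the $\cH$-valued solution of
\begin{equation}f_t+p_t=f_{rr}-2Ajf_r,\qquad f(0,t)=f_r(0,t)=0.\label{sideways}\end{equation}
It is found by solving $f_i''-2Ajf_i'=(i+1)(f_{i+1}+p_{i+1})$ for decreasing $i$. The contribution of $p_k$ to $|f_i|_{\cH}$ is $O(\eps^3r^{2k+1-2i})$ for $i<k$, and zero otherwise. The contribution of $p_{4\ell}$ is $O(\eps^4r^{8\ell-2i})$. For $\lambda\le r\le2$ we have $\eps\rho^{2\ell}\lesssim r$. So, as a 3-form in this region,
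\begin{equation}|f|_m\lesssim\eps^3\rho^{2k-2},\qquad|f_t|_m\lesssim\eps^3\rho^{2k-4}.\label{fbound}\end{equation}
The recursion also gives
\begin{equation}f(r,0)=-\frac{\eps^3k!}{(2k+1)!}r^{2k+1}b+O(\eps^3r^{2k-1}),\label{fzero}\end{equation}
where the remainder is measured as a 3-form.

Take $\Gamma=\chi\zeta f$ in (\ref{ansatz}). Then $|\eta|_m\lesssim\eps^3s^{-1}\rho^{2k-2}$. On $\{2\lambda\le r\le1\}$, equations (\ref{radial}) and (\ref{sideways}) give
\[E=\big[P(\psi_\lambda+\dd f)-P(\psi_\lambda)-DP_{\psi_C}(\dd f)\big]-\partial_t(B_\lambda-B_C-p).\]
Using $\psi_\lambda-\psi_C=O(\lambda^3r^{-3})$, (\ref{scaled}) and (\ref{fbound}), we obtain
\[|E|_m\lesssim\eps^3\lambda^3s^{-5}\rho^{2k-2}+\eps^6s^{-3}\rho^{4k-4}.\]
On $\{r\le2\lambda\}$, each of $P(\psi_a)-P(\psi_\lambda)$, $\partial_tB_\lambda$ and $\partial_t\Gamma$ is $\lesssim\lambda/|t|$, so the same bound holds. On $\{r\ge1\}$, $|E|_0\lesssim\eps^3$ by (\ref{small}).

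Choose a generic $n\in(10\ell-3,10\ell-\frac52)$. Since $\lambda\le s$ and $\lambda\le\rho^{2\ell}$, on $\{r\le1\}$ we have
\[\frac{|E|_m}{\eps^3W}\lesssim\rho^{10\ell-2-2\ell\delta+\delta-n}+\rho^{12\ell-3-n}\lesssim1.\]
So Theorem \ref{perturb} applies. The solution is $C^0$-close to $\hat\psi$ and cohomologous to it, so it is in the prescribed classes. Its torsion satisfies
\[|\bT|\lesssim\eps^3+\eps^3s^{-2}\rho^{2k-2}+\eps^3s^{-4}\rho^n(\rho/s)^{7\delta}.\]
This is bounded where $s\ge\sqrt{|t|}$. Elsewhere it is
\[\lesssim\eps^3+\lambda/|t|+\eps^{-1-7\delta}|t|^{n/2-4\ell-7\delta\ell},\]
and the last exponent exceeds $\ell-2>0$. Thus the torsion is bounded.

On compact subsets of $M_0$, $\partial_t\beta$ is bounded in every $C^m$ near $t=0$. So $\beta(0)$ exists, and $|\beta(0)|_2\lesssim\eps^3s^{n-2}$. Together with (\ref{fzero}), this gives (\ref{limit}).
\end{proof}

\section{The G$_2$ flop}

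The sign of the leading term in (\ref{limit}) is the reason for the flop. If we evolved this term by the heat equation, matching it with (\ref{scaled}) would require $\lambda^3<0$. For the permuted filling, the sign is reversed.

\begin{theorem}\label{after}
For small $\eps$ and some $T'>0$, there is a solution of (\ref{gauged}) on $M'\times(0,T')$ which converges to (\ref{limit}) in $C^\infty_{loc}(M_0)$ as $t\to0$.
\end{theorem}
\begin{proof}
The classes $x_i^*[\mathrm{Vol}_{S^3}]$ span $H^3(\Sigma)$ and have sum zero. So a cyclic permutation acts on $\cH$ as a rotation through $\pm2\pi/3$. In this proof, $e,b,B_\lambda,\theta_\lambda$ refer to the filling $M'$. In this notation, the vector $-b$ in (\ref{limit}) becomes $\frac12b+qe$, with $q=\pm\sqrt3/2$.

Let $\Phi(r,t)$ be the $\cH$-valued solution of the heat equation on $\mathbb R$, given by the heat kernel, with initial data
\[\Phi(r,0)=\frac{\eps^3k!}{(2k+1)!}\Big(\frac12r^{2k+1}b+q|r|^{2k+1}e\Big).\]
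It is parabolically homogeneous of degree $2k+1$, and smooth on $\{t\ge0\}$ away from $(0,0)$. By parity and (\ref{lambda}),
\[\Phi_r(0,t)=\tfrac12\eps^3t^kb=\lambda^3b,\qquad\Phi(0,t)=c(t)e,\]
where $c$ is a constant multiple of $\eps^3t^{k+1/2}$. Let $f=\Phi-ce-\lambda^3rb$. It vanishes to second order at $r=0$. So, as a 3-form,
\[|f|_m\lesssim\eps^3r^{-1}\rho^{2k-1},\qquad f_t+\dot ce+\partial_t(\lambda^3)rb=f_{rr}.\]
In (\ref{ansatz}), take
\[\Gamma=\chi\,(c\theta_\lambda+\zeta f)+(1-\chi(r/\sqrt t))\gamma.\]
Then $\psi_a\to\psi(0)$ in $C^\infty_{loc}(M_0)$. Since $\dd\theta_\lambda=0$, we have $|\eta|_1\lesssim\eps^3s^{-2}\rho^{2k-1}$.

On $\{2\lambda\le r\le1\}$, the equation for $f$ cancels the main terms of $E$. What remains satisfies
\begin{equation}|E|_0\lesssim\eps^3\lambda^3s^{-6}\rho^{2k-1}+\eps^6s^{-5}\rho^{4k-2}+\eps^3s^{-2}\rho^{2k-1}+\lambda^4t^{-1}s^{-3}.\label{forwarderror}\end{equation}
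The first term comes from $\psi_\lambda-\psi_C$ and the remainders in (\ref{scaled}). The second is quadratic in $\eta$. The third bounds the terms involving $A$ or $\gamma$. The fourth is $\partial_t(\lambda^4h_0)$. On $\{r\le2\lambda\}$, each of $P(\psi_a)-P(\psi_\lambda)$, $\partial_tB_\lambda$ and $\partial_t\Gamma$ is $\lesssim t^{-1/2}$, so (\ref{forwarderror}) still holds. On $\{r\ge1\}$, $|E|_0\lesssim\eps^3$.

Divide the four terms of (\ref{forwarderror}) by $\eps^3s^{\delta-4}\rho^{2k+1-\delta}$. The quotients are bounded by multiples of
\[\lambda^{1-\delta}\rho^{\delta-2},\qquad\eps^3s^{-1-\delta}\rho^{2k-3+\delta},\qquad1,\qquad\lambda/t.\]
The second is $\lesssim\eps^3+\lambda^{2-\delta}t^{-3/2}$. So all four are bounded, because $\lambda\le t^3$. Thus (\ref{hypothesis}) holds for any generic $n\in(2k+\frac12,2k+1)$. The higher norms are estimated in the same way, and Theorem \ref{perturb} gives the solution.
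\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The constant in (\ref{limit}) does not depend on $\eps$ or $T$. So we can choose $\eps$ small enough for both Theorem \ref{before} and Theorem \ref{after}. Shrink the two time intervals to a common length. Pull back by the flows of $-V(\dd\beta)$, and undo the scaling of Section 3. This gives solutions of (\ref{flow}).

For co-closed structures, $R=(\mathrm{Tr}\bT)^2-|\bT|^2$ \cite{Grigorian}. So property 1 follows from Theorem \ref{before}.

Before pulling back, $|\psi-\hat\psi|_m$ is bounded for every $m$. It tends to zero on $\{r\le\sqrt{|t|}\}$ as $t\to0$. Hence $|\mathrm{Rm}|\le Cs^{-2}\le C\lambda^{-2}$, and $\lambda^{-4}m_{1/\lambda}^*\psi\to\psi_Y$ smoothly on compact sets. Since $Y$ is not flat, property 2 follows.

On each side, $V(\dd\beta)$ extends continuously to $t=0$ in $C^\infty_{loc}(M_0)$. Integrate $-V(\dd\beta)$ starting from $M_0\times\{0\}$. A trajectory exists for a short time, and then continues in the closed manifold $M$ or $M'$. This defines the two embeddings. The pulled back family is continuous at $t=0$ in $C^\infty_{loc}$ and solves (\ref{flow}) for $t\neq0$. It is therefore smooth, which is property 3.

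By (\ref{limit}), $\psi(0)-\psi_C=O(r^{2k-3})$, so the singular points are conical. On both sides, each component of $\{r\le\varrho\}$ has diameter $\lesssim\varrho+\lambda$, and the metrics converge smoothly outside this set. This proves property 4.
\end{proof}

\begin{proof}[Proof of Corollary \ref{exotic}]
The manifold $M'$ is spin and $\Omega_7^{\mathrm{Spin}}=0$. By surgery below the middle dimension, $M'$ bounds a 3-connected 8-manifold. By duality, the reduced homology of this 8-manifold is free and concentrated in degree 4. By Smale \cite{Smale}, it is obtained from $D^8$ by attaching 4-handles. After a connected sum with $\mathbb{HP}^2$, there is at least one handle. So $M'$ is obtained from $S^7$ by surgery along a non-empty framed link of 3-spheres, and Theorem \ref{main} applies.
\end{proof}

The proof of Theorem \ref{after} works for either non-trivial cyclic permutation, chosen independently at each singular point. So the continuation is not unique. For example, take the standard sphere $S^3\subset S^7$ with its standard framing. Then the same solution for $t<0$ continues both on $S^3\times S^4$ and on $S^7$.

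\begin{thebibliography}{99}
\bibitem{Acharya} B. Acharya, On realising $N=1$ super Yang-Mills in M theory, hep-th/0011089.
\bibitem{ADS} S. Angenent, P. Daskalopoulos and N. Sesum, Type II smoothing in mean curvature flow, arXiv:2108.08725.
\bibitem{AK} S. Angenent and D. Knopf, Ricci solitons, conical singularities, and nonuniqueness, Geom. Funct. Anal. 32 (2022).
\bibitem{AMV} M. Atiyah, J. Maldacena and C. Vafa, An M-theory flop as a large $N$ duality, hep-th/0011256.
\bibitem{AW} M. Atiyah and E. Witten, M-theory dynamics on a manifold of G$_2$ holonomy, hep-th/0107177.
\bibitem{Brandt} A. Brandt, Interior Schauder estimates for parabolic differential- (or difference-) equations via the maximum principle, Israel J. Math. 7 (1969).
\bibitem{BS} R. Bryant and S. Salamon, On the construction of some complete metrics with exceptional holonomy, Duke Math. J. 58 (1989).
\bibitem{Cheeger} J. Cheeger, Spectral geometry of singular Riemannian spaces, J. Differential Geom. 18 (1983).
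\bibitem{Chen} G. Chen, Shi-type estimates and finite time singularities of flows of G$_2$ structures, Q. J. Math. 69 (2018).
\bibitem{CN} D. Crowley and J. Nordstr\"om, New invariants of G$_2$-structures, arXiv:1211.0269.
\bibitem{DMWZZ} M. del Pino, M. Musso, J. Wei, Q. Zhang and Y. Zhou, Type II finite time blow-up for the three dimensional energy critical heat equation, arXiv:2002.05765.
\bibitem{DS} S. Dwivedi and R. Singhal, Solutions and singularities of the Ricci-harmonic flow and Ricci-like flows of G$_2$-structures, arXiv:2601.16832.
\bibitem{FY} J. Fine and C. Yao, Hypersymplectic 4-manifolds, the G$_2$-Laplacian flow, and extension assuming bounded scalar curvature, Duke Math. J. 167 (2018).
\bibitem{Grigorian} S. Grigorian, Short-time behaviour of a modified Laplacian coflow of G$_2$-structures, Adv. Math. 248 (2013).
\bibitem{KL} S. Karigiannis and J. Lotay, Deformation theory of G$_2$ conifolds, arXiv:1212.6457.
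\bibitem{KMT} S. Karigiannis, B. McKay and M.-P. Tsui, Soliton solutions for the Laplacian coflow of some G$_2$-structures with symmetry, Differential Geom. Appl. 30 (2012).
\bibitem{LiLi} C. Li and Y. Li, Long-time existence of some geometric flows with bounded scalar curvature, arXiv:2606.10354.
\bibitem{Lieberman} G. Lieberman, Intermediate Schauder theory for second order parabolic equations IV, Differential Integral Equations 5 (1992).
\bibitem{LM} R. Lockhart and R. McOwen, Elliptic differential operators on noncompact manifolds, Ann. Scuola Norm. Sup. Pisa 12 (1985).
\bibitem{LW} J. Lotay and Y. Wei, Laplacian flow for closed G$_2$ structures: Shi-type estimates, uniqueness and compactness, Geom. Funct. Anal. 27 (2017).
\bibitem{Mayther} L. Mayther, Relative $h$-principles for closed stable forms, arXiv:2309.08721.
\bibitem{MS} A. Moroianu and U. Semmelmann, The Hermitian Laplace operator on nearly K\"ahler manifolds, arXiv:0810.0164.
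\bibitem{OpenAI} OpenAI, A closed Ricci flow with bounded scalar curvature and finite-time curvature blowup, preprint (2026), github.com/openai/math.
\bibitem{Smale} S. Smale, On the structure of manifolds, Amer. J. Math. 84 (1962).
\bibitem{St1} M. Stolarski, Existence of mean curvature flow singularities with bounded mean curvature, Duke Math. J. 172 (2023).
\bibitem{St2} M. Stolarski, Curvature blow-up in doubly-warped product metrics evolving by Ricci flow, Mem. Amer. Math. Soc. (2024).
\bibitem{Velazquez} J. Vel\'azquez, Curvature blow-up in perturbations of minimal cones evolving by mean curvature flow, Ann. Scuola Norm. Sup. Pisa 21 (1994).
\end{thebibliography}
\end{document}
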